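\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newcommand{\E}{\mathbb{E}}
\begin{document}

\begin{center}
{\Large\bf Random Divisors and an Explicit Formula for Ricci-Flat Swiss-Cheese Metrics, Uniform in the Large Volume Limit}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We obtain the Ricci-flat metric of the Swiss-Cheese Calabi-Yau in ${\bf WCP}^4[1,1,1,6,9]$, and of every other projective Calabi-Yau manifold, as a limit of explicit finite-dimensional integrals. Consider the divisor of degree $k$ through the largest possible number of independent points drawn from the measure $|\Omega|^2$. We prove that this divisor, divided by $k$, converges to the Ricci-flat K\"ahler form. Averaging over the points proves a formula for the K\"ahler potential proposed by Berman. For threefolds the $L^1$ error in the potential is ${\cal O}(k^{-3/26}\sqrt{\ln k})$, with a constant that stays bounded in the Swiss-Cheese large volume limit. After an explicit smoothing, the metrics converge with all derivatives on the whole manifold in each fixed K\"ahler class. We also prove that Donaldson's balanced potentials converge uniformly in the large volume limit.
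\end{abstract}

\section{Introduction and Review of Setup}

The kinetic terms of a mobile $D3$-brane depend on the Ricci-flat metric of the compactification manifold. In Large Volume Scenarios \cite{BBCQ} this metric is needed when one divisor is much smaller than the bulk, that is, close to the boundary of the K\"ahler cone. Yau's theorem \cite{Yau} guarantees that the metric exists but gives no formula for it. Motivated by $D3/D7$ $\mu$-split supersymmetry, Misra \cite{Misra}, following \cite{DM}, wrote down a Donaldson-type ansatz for the Swiss-Cheese hypersurface in ${\bf WCP}^4[1,1,1,6,9]$. One coefficient was tuned so that the metric is Ricci-flat to about ten percent near a chosen $D3$-brane position, at volume ${\cal V}\sim10^6$. This is the result that we improve. We replace it by an exact limit formula on the whole manifold, with a proved error bound.

Several other approaches are known. Donaldson's balanced metrics converge in a fixed K\"ahler class \cite{Don,Keller,BBGZ}, but each is defined by a nonlinear fixed-point equation. Analytic expressions with moduli dependence have been fitted to numerical metrics \cite{CLLN}. Gluing describes the metric near an orbifold limit \cite{Joyce}, and even gives full asymptotic expansions \cite{Ben}, but it takes the Ricci-flat orbifold metric as input. Explicit expansions around flat torus orbifolds were given for K3 in \cite{KTZ}. Recently Fu, Liu, Xiao and Yau \cite{FLXY} obtained convergent series for Kummer manifolds and a special Schoen threefold, in classes near such flat limits. The orbifold limit of the Swiss-Cheese hypersurface is not flat, so these series do not apply to it.

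The closest work to ours is Berman's probabilistic approach to K\"ahler-Einstein metrics \cite{B1,B2}. He proved convergence of his point processes at positive inverse temperature, which covers negative Ricci curvature. For the Calabi-Yau equation, which corresponds to inverse temperature zero, he proposed formula (\ref{eq:KL}) below, up to normalization. In \cite[Section 3]{B3} its convergence is tied to a zero-free hypothesis on the partition functions. We know of no earlier unconditional proof in general dimension. We give one, with a rate that is uniform in the K\"ahler class, and we show that a single random sample already converges. In the equidistribution theorem of Shiffman and Zelditch \cite{SZ}, the limiting metric is used to define the random sections. Here only the holomorphic volume form is used.

We now fix the notation and list the known results that we need. The general theorems are stated and proved in {\bf 2}, and are applied to the Swiss-Cheese Calabi-Yau in {\bf 3}.

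Let $X$ be a connected projective $n$-fold with a nowhere vanishing holomorphic $n$-form $\Omega$. Let $\mu$ be the probability measure proportional to $i^{n^2}\Omega\wedge\bar\Omega$. Means, the norms $\|\cdot\|_p$ and the inner product $\langle\cdot,\cdot\rangle$ refer to $\mu$. We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$.

Fix a bounded set ${\cal C}$ of K\"ahler classes whose volumes are bounded away from zero. It may accumulate on the boundary of the K\"ahler cone. Let $L$ be a line bundle and $k$ a large real number with $c_1(L)/k\in{\cal C}$. Let $\omega$ be the Ricci-flat K\"ahler form in the class $c_1(L)/k$, so that
\[
\omega^n/n!=V\mu
\]
for a constant $V$. Give $L$ a Hermitian metric $h$ with curvature $k\omega$. In a local holomorphic frame $h=e^{-kK}$, where $K$ is the geometric K\"ahler potential: $dd^cK=\omega$. The letter $C$ denotes positive constants that depend only on $X$ and ${\cal C}$, and ``$k$ large'' means $k\ge C$.

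Let $s_1,\dots,s_N$ be a basis of $H^0(X,L)$ and put
\[
D(y_1,\dots,y_N)=\det\big(s_a(y_j)\big)_{a,j=1}^N .
\]
Draw $y_2,\dots,y_N$ independently from $\mu$. Almost surely exactly one divisor $\Sigma\in|L|$ passes through these points, namely the zero divisor of $\sigma=D(\,\cdot\,,y_2,\dots,y_N)$. Fix a point $z_*$ outside the base locus of $L$ and define, in local frames,
\begin{equation}\label{eq:KL}
K_L(z)=\frac1k\int_{X^{N-1}}\ln\left|\frac{D(z,y_2,\dots,y_N)}{D(z_*,y_2,\dots,y_N)}\right|^2d\mu(y_2)\cdots d\mu(y_N).
\end{equation}
The ratio is independent of the basis and of the frames at the $y_j$. No metric enters the definition of $\Sigma$ or of $K_L$.

The unknown metric $\omega$ is used only in the proofs. Normalize its Riemannian metric to equal $|dz|^2$ at a point where $\omega=dd^c|z|^2$. Then $d{\rm vol}=\pi^nV\,d\mu$, and $\Delta={\rm tr}_\omega dd^c$ is one quarter of the Riemannian Laplacian. Let $P_t=e^{t\Delta}$, with kernel $p_t(x,z)$ relative to $\mu$. Let ${\cal P}$ be the set of $\omega$-plurisubharmonic functions of mean zero. We use the following facts.

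\medskip
\noindent{\bf (F1) Number of sections.} By Kodaira vanishing and Riemann-Roch, $|N-Vk^n|\le Ck^{n-1}$.

\medskip
\noindent{\bf (F2) Exponential integrability.} There is $\alpha>0$, depending only on $X$ and ${\cal C}$, such that
\begin{equation}\label{eq:exp}
\int e^{\alpha|u|}d\mu\le C\qquad\text{for all }u\in{\cal P}.
\end{equation}
For a fixed K\"ahler form $\omega_0$ in place of $\omega$, this is the H\"ormander-Tian estimate \cite{Tian}, together with the standard upper bound for $\omega_0$-plurisubharmonic functions of mean zero. To make it uniform, choose $\omega_0$ so large that each class in ${\cal C}$ has a smooth representative $\theta\le\omega_0$. Write $\omega=\theta+dd^cF$ with $F$ of mean zero. Both $F$ and $u+F$ are $\omega_0$-plurisubharmonic, so Cauchy-Schwarz gives (\ref{eq:exp}). In particular $\|u\|_2\le C$ on ${\cal P}$.

\medskip
\noindent{\bf (F3) Diameter and heat kernel.} Ricci-flat K\"ahler metrics on $X$ in a bounded set of classes have bounded diameter \cite{Tos}. By Bishop-Gromov, the volume ratio
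\[
v_x(r)={\rm vol}\,B(x,r)\big/(\pi^nr^{2n}/n!)
\]
satisfies $v_x(r)\le1$ for all $r$, and $v_x(r)\ge1/C$ for $r\le1$. The heat kernel bounds of Cheeger-Yau \cite{CY} and Li-Yau \cite{LY} for nonnegative Ricci curvature then give
\begin{equation}\label{eq:heat}
Vt^{-n}e^{-d(x,z)^2/t}\le p_t(x,z)\le Ct^{-n}\qquad(0<t\le2).
\end{equation}
Hence $\|P_tf\|_\infty\le Ct^{-n/2}\|f\|_2$ for $t\le1$. The first nonzero eigenvalue of $-\Delta$ is at least $1/C$ \cite{LY}, so
\begin{equation}\label{eq:gap}
\|P_tf\|_\infty\le Ce^{-t/C}\|f\|_\infty\qquad\text{for all $t\ge0$, if }\textstyle\int f\,d\mu=0 .
\end{equation}

\noindent{\bf (F4) Regularity scale.} Let $r_x$ be the largest $r\le1$ such that $|{\rm Rm}|\le r^{-2}$ on $B(x,r)$. Cheeger and Naber \cite{CN} proved the following for Einstein manifolds with bounded Ricci curvature. In a unit ball whose volume is bounded below, the set $\{r_x\le r\}$ has volume at most $C_qr^{2q}$, for each $q<2$. Taking $q=3/2$ and using (F3), we get $\int r_x^{-2}d\mu\le C$.

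\section{Obtaining Ricci-Flat Metrics from Random Divisors}

Define the random function
\[
u=\frac1k\ln|\sigma|_h^2-\frac1k\int\ln|\sigma|_h^2\,d\mu\ \in{\cal P}.
\]
By the Poincar\'e-Lelong formula, $dd^cu=\frac1k[\Sigma]-\omega$. Our main result is that $u$ is small.

\begin{theorem}\label{th:main}
Put $\varepsilon_k=k^{-n/(6n+8)}\sqrt{\ln k}$. For $k$ large and $c_1(L)/k\in{\cal C}$,
\begin{equation}\label{eq:main}
\E\|u\|_1\le C\varepsilon_k .
\end{equation}
Consequently there is a constant $c_L$ such that
\begin{equation}\label{eq:cons}
\|K_L-K-c_L\|_1\le C\varepsilon_k,\qquad
\E\,\sup_\Xi\left|\frac1k\int_\Sigma\Xi-\int_X\omega\wedge\Xi\right|\le C\varepsilon_k ,
\end{equation}
where $\Xi$ runs over the smooth real $(n-1,n-1)$-forms with $|dd^c\Xi|\le\mu$.
\end{theorem}

A smooth metric $he^{-kw}$ on $L$ is \emph{balanced}, in the sense of \cite{Don}, if $\sum_a|s_a|_h^2e^{-kw}$ is constant for a basis that is orthonormal in $L^2(e^{-kw}\mu)$. The corresponding K\"ahler potential is $K+w$. Part of our proof gives a uniform estimate for these metrics too.

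\begin{theorem}\label{th:bal}
Let $k$ be large and $c_1(L)/k\in{\cal C}$. If $he^{-kw}$ is balanced and $w$ has mean zero, then $\|w\|_1\le Ck^{-1/2}\ln k$.
\end{theorem}

In a fixed class, Ricci-flatness is not needed. This gives Berman's formula for every smooth volume form.

\begin{theorem}\label{th:gen}
Let $X$ be any connected projective manifold, $L_0$ an ample line bundle and $\mu$ a smooth positive probability volume form. Let $\omega\in c_1(L_0)$ solve $\omega^n/n!=V\mu$. Then (\ref{eq:main}) and (\ref{eq:cons}) hold for $L=L_0^{\otimes k}$, with $C$ depending on $(X,L_0,\mu)$.
\end{theorem}

The proof runs as follows. In {\bf 2.1} and {\bf 2.2} we show that a weight of mean zero is close to zero if its Gram determinant is not too large. In {\bf 2.3} we show that the $N$ Lagrange interpolation sections of $N$ random points all have nearly the same logarithmic profile. In {\bf 2.4}, Hadamard's inequality shows that the Gram determinant of this common profile is not too large.

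\subsection{Bounding the Bergman Density by the Entropy of the Heat Kernel}

For a bounded measurable real function $\chi$, put
\[
\|s\|_\chi^2=\int|s|_h^2e^{-k\chi}d\mu,\qquad
\beta_\chi(x)=\frac1N\sup_{s\ne0}\frac{|s(x)|_h^2e^{-k\chi(x)}}{\|s\|_\chi^2}.
\]
In an orthonormal basis $\beta_\chi=\frac1N\sum_a|s_a|_h^2e^{-k\chi}$, so $\int\beta_\chi\,d\mu=1$. The usual expansion of $\beta_\chi$ needs curvature bounds, and these fail when a divisor shrinks. Uniform $L^p$ asymptotics without such bounds were studied in \cite{Zhou}. We need a quantitative upper bound that allows rough weights. We obtain it from the Nash entropy of the heat kernel (see \cite{Ni} for this quantity).

\begin{lemma}\label{lem:ent}
For $0<t\le1$ there is a function $\kappa_t$ with $0\le\kappa_t\le C$ and $\int\kappa_t\,d\mu\le Ct$, such that
\[
\int p_t(x,z)\ln p_t(x,z)\,d\mu(z)\le\ln(Vt^{-n})-n+\kappa_t(x).
\]
\end{lemma}

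\begin{proof}
Fix $x$. Put $dm=Vt^{-n}d\mu=(\pi t)^{-n}d{\rm vol}$, $\Pi=t^np_t(x,\cdot)/V$ and $\Gamma=e^{-d^2/t}$, where $d=d(x,\cdot)$. Then $\int\Pi\,dm=1$, and the integral in the lemma equals $\ln(Vt^{-n})+\int\Pi\ln\Pi\,dm$.

By (\ref{eq:heat}), $\Gamma\le\Pi\le e^{c-1}$ for a uniform constant $c\ge1$. The mean value theorem gives $\Pi\ln\Pi\le\Gamma\ln\Gamma+c(\Pi-\Gamma)$. Therefore
\begin{align*}
\int\Pi\ln\Pi\,dm&\le c-\int(c+d^2/t)\,e^{-d^2/t}dm\\
&=c-\int_0^\infty(c-1+\xi)e^{-\xi}\,\frac{\xi^n}{n!}\,v_x(\sqrt{t\xi})\,d\xi=-n+\kappa_t(x),
\end{align*}
where
\[
\kappa_t(x)=\int_0^\infty(c-1+\xi)e^{-\xi}\,\frac{\xi^n}{n!}\,\big(1-v_x(\sqrt{t\xi})\big)\,d\xi\ \in[0,c+n].
\]

On $B(x,r_x)$ the curvature is at most $r_x^{-2}$ and the volume ratio is bounded below. By \cite{CGT}, the injectivity radius at $x$ is at least $r_x/C$. Volume comparison under an upper curvature bound now gives
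\[
1-v_x(r)\le Cr^2/r_x^2
\]
for $r\le r_x/C$. After enlarging $C$, this holds trivially for all larger $r$. Thus $\kappa_t(x)\le Ct/r_x^2$, and (F4) completes the proof.
\end{proof}

If $s$ is a nonzero section, then $f=\frac1k\ln|s|_h^2$ satisfies $\Delta f\ge-n$ as a distribution. So $P_tf+nt$ increases with $t$. It tends to $f$ as $t\to0$ wherever $s\ne0$. Hence, at every point,
\begin{equation}\label{eq:sub}
f\le P_tf+nt .
\end{equation}

\begin{lemma}\label{lem:berg}
There is a function $\kappa$ with $0\le\kappa\le C$ and $\int\kappa\,d\mu\le C/k$ such that, for every bounded $\chi$,
\[
\beta_\chi\le\exp\big(\kappa+k(P_{1/k}\chi-\chi)\big).
\]
\end{lemma}

\begin{proof}
Let $p=p_{1/k}(x,\cdot)$. Jensen's inequality gives $\int p\ln(|s|_h^2e^{-k\chi}/p)\,d\mu\le\ln\|s\|_\chi^2$. Combining this with (\ref{eq:sub}) at $t=1/k$,
\[
\ln|s(x)|_h^2\le n+\int p\ln|s|_h^2\,d\mu\le n+\ln\|s\|_\chi^2+kP_{1/k}\chi(x)+\int p\ln p\,d\mu .
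\]
Apply Lemma \ref{lem:ent} and the bound $Vk^n/N\le e^{C/k}$ from (F1). The claim follows with $\kappa=\kappa_{1/k}+C/k$.
\end{proof}

\subsection{Obtaining a Stability Estimate for the Gram Determinant}

From now on take $s_1,\dots,s_N$ orthonormal for the weight $\chi=0$. This changes neither $\Sigma$ nor $u$. Put
\[
\Phi(\chi)=\frac1{kN}\ln\det\left(\int h(s_a,s_b)\,e^{-k\chi}d\mu\right),\qquad\Phi(0)=0 .
\]
Up to sign and normalization, this is the functional used by Donaldson and by Berman and Boucksom \cite{BB}. The determinant equals
\begin{equation}\label{eq:andr}
\frac1{N!}\int_{X^N}|D|_h^2\,e^{-k\sum_j\chi(y_j)}d\mu^{N},
\end{equation}
so $\Phi$ is convex by H\"older's inequality. Its derivative at $\chi$ is $-\beta_\chi\mu$. Thus, for bounded $w$ and $\chi$,
\begin{equation}\label{eq:conv}
\Phi(w)\ge\Phi(\chi)-\int(w-\chi)\beta_\chi\,d\mu .
\end{equation}

\begin{lemma}\label{lem:stab}
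Let $w$ be a bounded function of mean zero that satisfies the bound (\ref{eq:exp}). For $k^{-1/2}\le\tau\le1$,
\[
\tau\|w\|_1\le\Phi(w)+C\tau^2\ln k .
\]
\end{lemma}

\begin{proof}
Let $f=-{\rm sgn}\,w+\int{\rm sgn}\,w\,d\mu$. It has mean zero, $|f|\le2$ and $\langle w,f\rangle=-\|w\|_1$. Define
\[
\chi=-\frac\tau k\sum_{j=0}^\infty P_{j/k}f .
\]
By (\ref{eq:gap}), the series converges and $\|\chi\|_\infty\le C\tau$. By telescoping, $k(P_{1/k}\chi-\chi)=\tau f$. Lemma \ref{lem:berg} gives
\[
0\le\beta_\chi\le e^{\kappa+\tau f}\le1+\tau f+C(\tau^2+\kappa).
\]
The remainder $\rho=\beta_\chi-1-\tau f$ has mean zero, so its $L^1$ norm is twice that of its positive part. Since $1/k\le\tau^2$,
\[
\|\rho\|_1\le C\tau^2,\qquad\|\rho\|_\infty\le C .
\]
In the same way $\|\beta_0-1\|_1\le C/k$, and therefore $\|\beta_\chi-\beta_0\|_1\le C\tau$.

By (\ref{eq:conv}) at the weight $0$, we have $\Phi(\chi)\ge-\langle\chi,\beta_0\rangle$. By (\ref{eq:conv}) at the weight $\chi$,
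\[
\Phi(w)\ge-\langle w,\beta_\chi\rangle+\langle\chi,\beta_\chi-\beta_0\rangle\ge\tau\|w\|_1-\langle w,\rho\rangle-C\tau^2 .
\]
Finally take $R=(2/\alpha)\ln k$. By (\ref{eq:exp}),
\[
|\langle w,\rho\rangle|\le R\|\rho\|_1+C\int_{|w|>R}|w|\,d\mu\le C\tau^2\ln k+C/k .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:bal}]
The balanced condition says that $\beta_w=1$. It also shows that $w$ is a constant plus $\frac1k\ln$ of a sum of squared norms of sections, so $w\in{\cal P}$. By (\ref{eq:conv}), $0=\Phi(0)\ge\Phi(w)+\int w\,d\mu=\Phi(w)$. Apply Lemma \ref{lem:stab} with $\tau=k^{-1/2}$.
\end{proof}

\subsection{Resampling One of the Points}

Let $y_1,\dots,y_N$ be independent with law $\mu$. Let $u_i\in{\cal P}$ be the function
\[
z\mapsto\frac1k\ln|D(y_1,\dots,y_{i-1},z,y_{i+1},\dots,y_N)|_h^2
\]
minus its mean. Thus $u_1=u$. Each $u_i$ is a symmetric function of the points other than $y_i$, and does not depend on $y_i$.

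\begin{lemma}\label{lem:pencil}
For $0<t\le1$,
\[
\E\|P_{2t}(u_1-u_2)\|_\infty\le Ct^{-3n/4}N^{-1/4}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: a pencil.} Condition on $y_3,\dots,y_N$. Almost surely the sections vanishing at these points form a two-dimensional space. For a suitable basis $\sigma_0,\sigma_1$ of it,
\[
Q(x,z):=\frac1k\ln|D(x,z,y_3,\dots,y_N)|_h^2=\frac1k\ln|\sigma_0(x)\sigma_1(z)-\sigma_1(x)\sigma_0(z)|_h^2 .
\]
Let $u^x$ be $Q(x,\cdot)$ minus its mean. Then $u^x\in{\cal P}$ for almost every $x$, and $u_1=u^{y_2}$, $u_2=u^{y_1}$. Put
\[
\bar u=\int u^x\,d\mu(x),\qquad A(x,z)=\bar u(z)-u^x(z).
\]
The kernel $A$ is $-Q$ centered in both variables. It is symmetric, and the operator $A$ on $L^2(\mu)$ annihilates constants. By (F2) its Hilbert-Schmidt norm, and hence its operator norm, is at most $C$.

\emph{Step 2: $A$ is positive semidefinite.} Let $\delta(x,z)$ be the chordal distance between the images of $x$ and $z$ under $[\sigma_0:\sigma_1]$. Here ${\bf CP}^1$ is viewed as a sphere of diameter one in ${\bf R}^3$. Then
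\[
kQ(x,z)=\ln\delta(x,z)^2+b(x)+b(z),\qquad b=\ln(|\sigma_0|_h^2+|\sigma_1|_h^2),
\]
and all these terms are integrable. We use the classical positivity of logarithmic energy, through the identity
\[
-\ln\delta^2=\int_0^\infty\big(e^{-\lambda\delta^2}-e^{-\lambda}\big)\frac{d\lambda}\lambda .
\]
The integrand is nonnegative because $\delta\le1$, so Fubini's theorem applies. For bounded real $f$ of mean zero we get
\[
\langle f,Af\rangle=\frac1k\int_0^\infty\frac{d\lambda}{\lambda}\iint e^{-\lambda\delta(x,z)^2}f(x)f(z)\,d\mu(x)\,d\mu(z)\ge0,
\]
since Gaussians on ${\bf R}^3$ are positive definite. Hence $0\le A\le C$, and
\begin{equation}\label{eq:A2}
\|Af\|_2^2\le C\langle f,Af\rangle .
\end{equation}

\emph{Step 3: $A$ is small on average.} For a fixed bounded $f$ of mean zero,
\[
\langle f,Af\rangle=-\E\big[f(y_2)\langle u_1,f\rangle\,\big|\,y_3,\dots,y_N\big].
\]
Take the full expectation. The symmetry of $u_1$ in $y_2,\dots,y_N$ and Cauchy-Schwarz give
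\begin{equation}\label{eq:EA}
\E\langle f,Af\rangle=-\frac1{N-1}\,\E\Big[\langle u_1,f\rangle\sum_{j=2}^Nf(y_j)\Big]
\le\frac{\|f\|_2}{\sqrt{N-1}}\big(\E\langle u_1,f\rangle^2\big)^{1/2}.
\end{equation}

\emph{Step 4: smoothing.} Take $f_z=p_t(z,\cdot)-1$. Then
\[
\|f_z\|_2^2=p_{2t}(z,z)-1\le Ct^{-n},\qquad\langle u_1,f_z\rangle=P_tu_1(z),\qquad Af_z(x)=P_t(\bar u-u^x)(z).
\]
Given $y_3,\dots,y_N$, the functions $u_1$ and $u_2$ are independent and identically distributed, with mean $\bar u$. By (\ref{eq:A2}), (\ref{eq:EA}) and Cauchy-Schwarz in $z$,
\begin{align*}
\E\|P_t(u_1-u_2)\|_2^2&=2\int\E\|Af_z\|_2^2\,d\mu(z)\\
&\le Ct^{-n/2}N^{-1/2}\big(\E\|P_tu_1\|_2^2\big)^{1/2}\le Ct^{-n/2}N^{-1/2}.
\end{align*}
The lemma follows from $\|P_{2t}g\|_\infty\le Ct^{-n/2}\|P_tg\|_2$.
\end{proof}

\subsection{Obtaining the K\"ahler Potential}

\begin{proof}[Proof of Theorem \ref{th:main}]
Set $t=k^{-n/(3n+4)}$, so that $t^{-3n/4}k^{-n/4}=t$. Define
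\[
w=\frac1N\sum_{i=1}^NP_{2t}u_i,\qquad\eta_i=2nt+\|P_{2t}u_i-w\|_\infty .
\]
The random weight $w$ is smooth and has mean zero. It satisfies (\ref{eq:exp}) by Jensen's inequality. By (\ref{eq:sub}), Lemma \ref{lem:pencil}, (F1) and the symmetry among the points,
\begin{equation}\label{eq:eta}
u_i\le w+\eta_i,\qquad\E\eta_i\le Ct .
\end{equation}

Choose a unit vector in each fibre $L_{y_j}$. Let $\ell_1,\dots,\ell_N$ be the Lagrange sections, defined by $\ell_i(y_j)=\delta_{ij}$. By Cramer's rule, $|\ell_i|_h^2=e^{k(u_i-u_i(y_i))}$. So (\ref{eq:eta}) gives
\[
\|\ell_i\|_w^2\le e^{k(\eta_i-u_i(y_i))}.
\]
Since $s_a=\sum_js_a(y_j)\ell_j$, the Gram determinant of the $s_a$ is $|D(y_1,\dots,y_N)|_h^2$ times that of the $\ell_i$. Hadamard's inequality bounds the latter by $\prod_i\|\ell_i\|_w^2$. Hence
\[
\Phi(w)\le\frac1{kN}\ln|D(y_1,\dots,y_N)|_h^2+\frac1N\sum_{i=1}^N\big(\eta_i-u_i(y_i)\big).
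\]

Now take expectations. We have $\E u_i(y_i)=0$, because $u_i$ has mean zero and is independent of $y_i$. By (\ref{eq:andr}), $\E|D|_h^2=N!$, so $\E\ln|D|_h^2\le N\ln N$. Therefore
\[
\E\Phi(w)\le\frac{\ln N}k+Ct\le Ct .
\]
Apply Lemma \ref{lem:stab} with $\tau=\sqrt{t/\ln k}$, which lies in $[k^{-1/2},1]$ for large $k$. This gives
\[
\E\|w\|_1\le C\sqrt{t\ln k}=C\varepsilon_k .
\]
Both $u_1$ and $w$ have mean zero, so (\ref{eq:eta}) gives $\|u_1\|_1=2\int u_1^+d\mu\le\|w\|_1+2\eta_1$. This proves (\ref{eq:main}).

By (\ref{eq:KL}), $K_L-K$ equals $\E u$ plus a constant. The constant is finite because $D(z_*,\cdot)$ is a nonzero holomorphic section on $X^{N-1}$. This gives the first bound in (\ref{eq:cons}). The second follows from $\frac1k\int_\Sigma\Xi-\int_X\omega\wedge\Xi=\int_X u\,dd^c\Xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:gen}]
Now $\omega$ is one fixed smooth metric and $\mu$ is its normalized volume. Facts (F1), (F2), the upper bound in (\ref{eq:heat}) and (\ref{eq:gap}) are standard in this setting. Apart from these, Ricci-flatness was used only in Lemma \ref{lem:ent}.

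In the notation of that lemma, the short-time expansion of the heat kernel gives $\Pi=\Gamma\,(1+{\cal O}(t+d^2))$ where $d^2\le(n+2)\,t\ln(1/t)$, and $\Pi={\cal O}(t^{n+2})$ elsewhere. In normal coordinates, $d{\rm vol}$ is $1+{\cal O}(d^2)$ times the Euclidean measure. Hence $\int\Pi\ln\Pi\,dm=-n+{\cal O}(t)$ uniformly in $x$, and the lemma holds with $\kappa_t=Ct$. The rest of the proof is unchanged.
\end{proof}

\subsection{Obtaining the Metric Tensor and a $D7$-Brane Interpretation}

To recover the metric pointwise, choose a smooth Hermitian metric $h_0$ on $L$, for instance one from the gauged linear sigma model. Write its curvature as $k\theta$. Let
\[
F_L(z)=\frac1k\int_{X^{N-1}}\ln|D(z,y_2,\dots,y_N)|_{h_0}^2\,d\mu^{N-1}-{\rm const},
\]
normalized to have mean zero. If $\omega=\theta+dd^cF$ with $F$ of mean zero, then $F_L-F=\E u$.

Fix a finite atlas and a subordinate partition of unity. Let $R_\delta$ be the operator that splits a function by the partition of unity, convolves each piece in its chart with an even mollifier of width $\delta$, and adds the results. Put
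\[
\omega_{L,\delta}=\theta+dd^cR_\delta F_L .
\]

\begin{corollary}\label{cor:smooth}
For each $m\ge0$ and small $\delta$, with norms taken in the fixed atlas,
\begin{equation}\label{eq:smooth}
\|\omega_{L,\delta}-\omega\|_{C^m}\le C_m\big(\delta^{-2n-m-2}\varepsilon_k+\delta^2\|F\|_{C^{m+4}}\big).
\end{equation}
In particular, fix the class and $\theta$, and take $\delta=1/\ln k$. Then $\omega_{L,\delta}$ is a K\"ahler form for large $k$. It converges to $\omega$ in $C^\infty(X)$, and its Ricci tensor tends to zero uniformly on $X$.
\end{corollary}

\begin{proof}
We have $\omega_{L,\delta}-\omega=dd^c\big(R_\delta\E u+R_\delta F-F\big)$. Use (\ref{eq:main}) and the mollifier bounds
\[
\|R_\delta f\|_{C^{j}}\le C_j\delta^{-2n-j}\|f\|_1,\qquad\|R_\delta f-f\|_{C^j}\le C_j\delta^2\|f\|_{C^{j+2}},
\]
with $j=m+2$.
\end{proof}

For a given $m$, the choice $\delta=\varepsilon_k^{1/(2n+m+4)}$ gives the power rate $\varepsilon_k^{2/(2n+m+4)}$. The estimate is also local: on a compact set, the norm of $F$ is needed only on a neighborhood of that set.

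The law of $\Sigma$ has a direct geometric meaning. Suppose that $L$ is very ample, and let $\Sigma=\{s=0\}$ be a smooth member of $|L|$. Parametrize nearby divisors by $s+\sum_{a=1}^{N-1}\zeta_at_a$, where $s,t_1,\dots,t_{N-1}$ is a basis of sections. Put
\[
\gamma_a={\rm Res}_\Sigma(t_a\Omega/s),\qquad G_{a\bar b}=i^{(n-1)^2}\int_\Sigma\gamma_a\wedge\bar\gamma_b .
\]
For $n=3$ this is, up to a constant, the kinetic metric for the deformations of a $D7$-brane on $\Sigma$ \cite{JL}. The next statement is a formula of Blaschke-Petkantschin type.

\begin{proposition}
The law of $\Sigma$ is the normalized Riemannian volume of $G$ on the space of smooth divisors in $|L|$.
\end{proposition}

\begin{proof}
Let $I$ be the manifold of tuples $(\Sigma,y_2,\dots,y_N)$ with $\Sigma$ smooth and all $y_j\in\Sigma$. It has dimension $n(N-1)$. Near $y_j$ write $\Omega=ds\wedge\gamma$, so that $\gamma_a=t_a\gamma|_\Sigma$. On $I$, at $\zeta=0$, we have $ds(y_j)=-\sum_at_a(y_j)d\zeta_a$. Hence
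\[
\bigwedge_{j=2}^N\Omega(y_j)=\pm\,d\zeta_1\wedge\dots\wedge d\zeta_{N-1}\wedge\det\big(\gamma_a(y_j)\big).
\]
The $\gamma_a$ are linearly independent, so this form is not identically zero. Thus $I\to X^{N-1}$ is dominant. It is generically one-to-one, because generic points determine $\Sigma$. We may therefore compute the law of $\Sigma$ by integrating the squared modulus of this form over the fibre $\Sigma^{N-1}$. As in (\ref{eq:andr}), the result is a constant times $\det G\,|d\zeta|^2$.
\end{proof}

So the Ricci-flat K\"ahler form is the large-$k$ limit of $[\Sigma]/k$ averaged over the moduli space of a probe $D7$-brane. No orientifold projection or tadpole condition is imposed in this statement.

\section{Obtaining Swiss-Cheese Metrics Uniformly in the Volume}

Let $X$ be the crepant resolution of the hypersurface used in \cite{Misra}:
\[
x_5^2+x_4^3-18\psi\,x_0x_1x_2x_3x_4x_5+x_0^6\big(x_1^{18}+x_2^{18}+x_3^{18}-3\phi\,x_1^6x_2^6x_3^6\big)=0 .
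\]
The coordinates $(x_1,\dots,x_5,x_0)$ have the two sets of weights $(1,1,1,6,9,0)$ and $(0,0,0,2,3,1)$. We fix any $(\psi,\phi)$ for which $X$ is smooth.

The geometry of $X$ is described in \cite{CFKM}. It is an elliptic fibration over ${\bf CP}^2$ with section $E=\{x_0=0\}$. Put $\Lambda=\{x_1=0\}$ and $H=E+3\Lambda$. The K\"ahler cone is spanned by $H$ and $\Lambda$, and
\[
H^3=9,\quad H^2\Lambda=3,\quad H\Lambda^2=1,\quad\Lambda^3=0,\quad c_2\cdot H=102,\quad c_2\cdot\Lambda=36 .
\]
The divisor that stays small at large volume is $E$; the loci $x_4=0$ and $x_5=0$ have classes $2H$ and $3H$. Write the physical K\"ahler class as
\[
[J]=\tfrac13(t_bH-t_sE),\qquad{\cal V}=\tfrac1{18}(t_b^3-t_s^3),\qquad{\rm vol}(E)=\tfrac12t_s^2 .
\]
The Swiss-Cheese large volume limit is $\epsilon=t_s/t_b\to0$. In this limit $E$ contracts to a ${\bf C}^3/{\bf Z}_3$ point. The limiting orbifold is not flat, because $c_2\cdot H\ne0$.

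Put $\omega=J/t_b$ and take
\[
{\cal C}=\big\{\tfrac13(H-\epsilon E):0<\epsilon\le\tfrac12\big\}.
\]
This set is bounded, and $V=(1-\epsilon^3)/18\ge7/144$ on it. So the constants of {\bf 2} are independent of $\epsilon$.

Let $L=aH+b\Lambda$, with integers $a\ge3$ and $1\le b\le3a$, and let $k=3a+b$. Then $c_1(L)/k\in{\cal C}$, with $\epsilon=b/k$. Riemann-Roch gives
\[
N=\frac{k^3-b^3}{18}+\frac{17a}2+3b .
\]
Work in the patch $x_0=x_2=1$, with $(z_1,z_2,z_3,z_4)=(x_1,x_3,x_4,x_5)$. There
\[
\Omega=\frac{dz_1\wedge dz_2\wedge dz_3}{2z_4-18\psi z_1z_2z_3}.
\]
The direct image of ${\cal O}(aE)$ on ${\bf CP}^2$ is ${\cal O}\oplus\bigoplus_{i=2}^a{\cal O}(-3i)$. Accordingly, a basis of $H^0(X,L)$ is given by the monomials
\begin{equation}\label{eq:mono}
z^{\bf m}=z_1^{m_1}z_2^{m_2}z_3^{m_3}z_4^{m_4},\qquad m_4\le1,\quad2m_3+3m_4\le a,\quad m_1+m_2+6m_3+9m_4\le k .
\end{equation}
Thus $D(y_1,\dots,y_N)=\det(y_j^{\bf m})$, and every ingredient of (\ref{eq:KL}) is explicit.

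\begin{corollary}
Let $J$ be the Ricci-flat K\"ahler form with $t_s/t_b=b/k\le\frac12$, and let $K_{\rm geom}=t_bK$ be its K\"ahler potential. Then, up to an additive constant,
\begin{equation}\label{eq:SC}
\frac{K_{\rm geom}(z)}{t_b}=\frac1k\int_{X^{N-1}}\ln\left|\frac{D(z,y_2,\dots,y_N)}{D(z_*,y_2,\dots,y_N)}\right|^2\prod_{j=2}^N\frac{\Omega\wedge\bar\Omega(y_j)}{\int_X\Omega\wedge\bar\Omega}\;+\;{\cal R}(z),
\end{equation}
where
\[
\|{\cal R}\|_1\le C\,k^{-3/26}\sqrt{\ln k}
\]
for large $k$. The constant $C$ depends only on $(\psi,\phi)$, and not on $t_s$, $t_b$ or ${\cal V}$. Moreover:
\begin{enumerate}
\item[(i)] For fixed $t_s/t_b$, the smoothed metrics of Corollary \ref{cor:smooth} converge to $J/t_b$ in $C^\infty$ on all of $X$, including the small divisor.
\item[(ii)] On each compact subset of $X\setminus E$, this convergence is uniform in $t_s/t_b$, if $\theta$ is chosen to depend affinely on $t_s/t_b$.
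\item[(iii)] Donaldson's balanced potential for the monomials (\ref{eq:mono}), normalized by $1/k$, is within $Ck^{-1/2}\ln k$ of $K_{\rm geom}/t_b$ in $L^1$, up to an additive constant. This bound is also uniform in the volume.
\end{enumerate}
\end{corollary}

\begin{proof}
Formula (\ref{eq:SC}) is Theorem \ref{th:main} with $n=3$. Statements (i) and (iii) are Corollary \ref{cor:smooth} and Theorem \ref{th:bal}.

For (ii), the limiting class $H/3$ is nef and big, with null locus $E$. By \cite{Tos}, as $\epsilon\to0$ the Ricci-flat metrics converge smoothly on compact subsets of $X\setminus E$. We also have $\|F\|_1\le C$, as in (F2). Interior elliptic estimates then bound every $C^m$ norm of $F$ on such sets, uniformly in $\epsilon$. Now use the local form of (\ref{eq:smooth}).
\end{proof}

If $[J]$ is itself integral, one may take $c_1(L)=[J]$. Then $k=t_b$ is comparable to ${\cal V}^{1/3}$, and the error in (\ref{eq:SC}) is ${\cal O}({\cal V}^{-1/26}\sqrt{\ln{\cal V}})$. It tends to zero in the large volume limit even when the small cycle is held fixed. At a fixed volume, the error is made as small as desired by taking multiples of $L$. Irrational ratios $t_s/t_b$ are reached by taking $b/k\to t_s/t_b$, because the Ricci-flat metric depends smoothly on its class inside the K\"ahler cone.

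\section{Conclusion and Discussion}

We have shown that independent points drawn from $|\Omega|^2$ determine the Ricci-flat metric of a projective Calabi-Yau manifold, through the divisor that they span. Averaging gives Berman's formula (\ref{eq:KL}), with no hypothesis on the partition function. The formula involves no iteration, no Green operator and no approximate background metric. For the Swiss-Cheese Calabi-Yau it takes the form (\ref{eq:SC}), and its error bound is uniform as the small divisor shrinks relative to the bulk. The two main steps were the entropy bound in {\bf 2.1}, which needs no pointwise curvature bound, and the positivity of the pencil kernel in {\bf 2.3}.

The result has limitations. We do not expect the exponent $3/26$ to be optimal. We have not evaluated the constants, so we claim no numerical accuracy at a specific volume such as ${\cal V}\sim10^6$. In a fixed class the known rates for balanced metrics are faster than ours; what is new in Theorem \ref{th:bal} is the uniformity. The $L^1$ bounds are uniform on all of $X$, but the pointwise bounds on the metric tensor are shown to be uniform in ${\cal V}$ only away from $E$. Finally, we have treated the classical metric only. We have not revisited the soft terms, the Higgs mass or the gluino lifetimes reviewed in \cite{Misra}.

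\end{document}
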